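\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\TS}{\mathcal{S}}
\newcommand{\Obs}{\mathsf{Obs}}
\newcommand{\BB}{\mathsf{BB}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\head}{\mathrm{head}}
\newcommand{\tail}{\mathrm{tail}}
\newcommand{\fleft}{\mathtt{left}}
\newcommand{\fright}{\mathtt{right}}
\newcommand{\ftop}{\mathtt{top}}
\newcommand{\fseed}{\mathtt{seed}}

\title{From Width-Based Theorem Proving to Undecidability:\\ The Minors Forced by Minimum Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

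\begin{document}
\maketitle

\begin{abstract}
Width-based automated theorem proving tests a conjecture on all graphs of treewidth at most $k$. It settles the conjecture outright whenever one can compute a width at which the search may stop. In this work, we show that no such width can be computed even for statements of the classical form ``every graph of minimum degree at least $d$ has a minor in the finite set $\F$''. The truth of these statements is undecidable. Equivalently, the degeneracy of a minor-closed class cannot be computed from its excluded minors.

Quantitatively, we prove that both the number and the largest treewidth of the minor-minimal graphs of minimum degree $d$ are at least $\BB(d^{\Omega(1)})$, where $\BB$ is the busy beaver function. For all large $d$, no list of these graphs can be proved complete in ZFC, if ZFC is consistent. Finally, although the existence of a minor of minimum degree at least $d$ can be tested in cubic time for each fixed $d$, a single algorithm that is polynomial for every fixed $d$ exists if and only if there is a p-optimal propositional proof system.
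\end{abstract}

\section{Introduction}
\subsection{Motivation}

A search for counterexamples proves a conjecture only if we know when it may stop. De Oliveira Oliveira and Urmian \cite{OU22} showed how to search through all graphs of treewidth at most $k$ in time double exponential in $k^{O(1)}$, for every conjecture that is a Boolean combination of conditions on degrees, connectivity, colorings, flows, Hamiltonian cycles and minors. They concluded by asking for further conjectures that can be reduced to graphs of bounded treewidth, as Kawarabayashi and Reed \cite{KR09} had done for each case of Hadwiger's conjecture with the irrelevant vertex technique.

For any one conjecture a sufficient width trivially exists. What matters is whether it can be computed from the statement. We answer this question negatively, already for the following old family of statements.

\begin{problem}[Unavoidable Minors]\label{problem:main}
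Given a positive integer $d$ and a finite set $\F$ of graphs, does every graph of minimum degree at least $d$ contain a member of $\F$ as a minor?
\end{problem}

If the answer is yes, we call $\F$ \emph{$d$-unavoidable}. This means precisely that the graphs with no minor in $\F$ are $(d-1)$-degenerate. For instance, $\{K_4\}$ is $3$-unavoidable \cite{Dirac52}, $\{K_5,K_{2,2,2}\}$ is $4$-unavoidable \cite{HJ63,FW10}, and Mader \cite{Mader68} found a $5$-unavoidable set of four graphs. In the notation of \cite{OU22}, the question is whether all non-empty simple graphs satisfy
\[
\texttt{MinDeg}_{\le}(d-1)\ \vee\ \bigvee_{H\in\F}\texttt{Minor}(H).
\]

This family looks well suited to the width-based approach. Let $\Obs(d)$ be the set of minor-minimal graphs of minimum degree at least $d$, up to isomorphism. It is finite by the graph minor theorem \cite{RS04}, and it contains a counterexample whenever $\F$ is not $d$-unavoidable. So one width, the largest treewidth $w(d)$ of a graph in $\Obs(d)$, suffices for all $\F$ at once. No smaller width does, as the sets $\F=\Obs(d)\setminus\{H\}$ show. We prove that $w(d)$ outgrows every computable function.

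\subsection{Our Results}

Our main theorem (Theorem \ref{theorem:reduction}) turns a Turing machine $M$ into a number $d$, polynomial in the size of $M$, and into graphs whose minors of minimum degree $d$ all contain a halting computation of $M$. It has four applications.

\begin{enumerate}
\item Problem \ref{problem:main} is undecidable, and no computable function of $d$ and $\F$ bounds the least treewidth of a counterexample (Theorem \ref{theorem:undecidable}). The same holds for $d$-regular graphs, for $d$-edge-connected graphs, and for statements of the form ``every $3$-connected $d$-regular graph with no minor in $\F$ is Hamiltonian''.

\item There is an $\varepsilon>0$ such that, for all large $d$, the set $\Obs(d)$ contains at least $\BB(\lfloor d^\varepsilon\rfloor)$ graphs, each of treewidth at least $\BB(\lfloor d^\varepsilon\rfloor)$ (Theorem \ref{theorem:growth}).

\item If ZFC is consistent, then for all large $d$ it does not prove that any explicitly given finite set of graphs of minimum degree at least $d$ is $d$-unavoidable (Theorem \ref{theorem:unprovable}). Thus the classifications for $d=3$ and $d=4$ have provable analogues for only finitely many $d$.

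\item Consider the problem of deciding whether a given graph has a minor of minimum degree at least $d$. It has one algorithm that is polynomial for every fixed $d$ if and only if a p-optimal propositional proof system exists (Theorem \ref{theorem:uniform}). Kraj\'{\i}\v{c}ek and Pudl\'ak \cite{KP89} conjectured that there is no such system. Under their conjecture the problem is therefore not in XP, let alone FPT, although each of its slices is solvable in cubic time.
\end{enumerate}

The difficulty is that taking minors destroys local structure, and that minimum degree supplies just one inequality per vertex. We place a nearly complete graph in each face of a plane triangulation, in such a way that Euler's formula is exactly tight. A minor of minimum degree $d$ is then a rearrangement of these blocks in which every degree is exactly $d$. The degree equations have unintended local solutions. However, one block cannot be discarded, and it forces the intended solution at its own vertices. From there the intended solution spreads, face by face, over a whole computation table.

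\subsection{Related Work}

The closest earlier work is that of Fijav\v{z} and Wood \cite{FW10}, who studied $\Obs(d)$ systematically. They showed that it contains all small $d$-regular graphs, built members with prescribed block structure by gluing dense graphs at cut vertices, and suggested that a complete description is probably out of reach. Our results make this suggestion precise. We use one of their lemmas (Lemma \ref{lemma:join}). The set $\Obs(5)$ was left open in their paper. Norin and Turcotte \cite{NT23} study the minimum degree that forces a single sparse minor.

The largest minimum degree of a minor of a graph is called its \emph{contraction degeneracy}. Bodlaender, Wolle and Koster \cite{BWK06} introduced it as a lower bound on treewidth. They proved that deciding whether it is at least $d$ is NP-complete, and polynomial for each fixed $d$.

Obstruction sets are computable for many minor-monotone parameters, including treewidth, pathwidth, genus and apex number \cite{Lagergren98,AGK08}. They cannot be computed from a program deciding an arbitrary minor-closed class \cite{FL89}, nor from a monadic second-order definition of it \cite{CDF97}. In these negative results the class is tailored to the machine being simulated. Here the parameter is fixed, and the only input is the number $d$. To our knowledge, no previously studied graph parameter was known to have uncomputable obstruction sets. The independence results of Friedman, Robertson and Seymour \cite{FRS87} are of a different nature: they concern the graph minor theorem itself, which is provable in ZFC. For dense graphs, a comparable limit on automated reasoning is the undecidability of linear inequalities between homomorphism densities, due to Hatami and Norine \cite{HN11}.

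Three ingredients of our proofs are standard: the simulation of machines by tilings with a fixed origin \cite{Buchi62}, the use of power sums to obtain integers with distinct short sums, and the link between parameterized halting problems and p-optimal proof systems, due to Chen and Flum \cite{CF10,CF12}.

\section{Preliminaries}

Graphs are finite, simple and non-empty, except for the infinite lattice defined below. We write $\delta(G)$ for the minimum degree and $\tw(G)$ for the treewidth of $G$. A \emph{model} of $H$ in $G$ assigns disjoint non-empty connected subsets of $V(G)$, called \emph{branch sets}, to the vertices of $H$, so that the sets of adjacent vertices are joined by an edge of $G$. The graph $H$ is a \emph{minor} of $G$ if a model exists. We identify the vertices of $H$ with their branch sets.

We use three general theorems. Every set of graphs has finitely many minor-minimal members up to isomorphism \cite{RS04}. There is one algorithm that tests whether $H$ is a minor of $G$ and runs in cubic time for each fixed $H$ \cite{RS95}. Given $k$ and an MSO$_2$ sentence, one can decide whether the sentence holds in all graphs of treewidth at most $k$ \cite{Courcelle90,Seese91}.

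A \emph{triangulation} is a graph with $n\ge4$ vertices drawn on the sphere so that all faces are triangles. It has $3n-6$ edges and $2n-4$ faces. A \emph{corner} is a pair $(v,f)$, where $v$ is a vertex of the face $f$.

The \emph{triangular lattice} $\Lambda$ has vertex set $\Z^2$. Two points are adjacent if they differ by one of the six \emph{directions} $\pm(1,0),\pm(0,1),\pm(1,1)$. We let
\[
Q_s=\{(x,y)\in\Z^2 : 0\le x\le y\le s\}.
\]
The induced subgraph $\Lambda[Q_s]$ contains a square grid with $\lfloor s/2\rfloor+1$ vertices on a side, and it has treewidth at least $s/2$.

A \emph{machine} $M$ is a nondeterministic Turing machine with one tape, infinite to the right. It starts in cell $0$ of a blank tape, and each step moves the head left or right. A \emph{halting run} is one that reaches the halting state without leaving the tape. We write $|M|\geq 2$ for the number of states plus the number of symbols. The busy beaver number $\BB(n)$ is the largest number of steps made by a halting deterministic $n$-state, $2$-symbol Turing machine on a blank two-way tape. It eventually exceeds every computable function \cite{Rado62}.

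\section{Decorated Triangulations}

In this section, we define graphs whose minors of large minimum degree can be described completely. Fix an odd integer $D\ge 7$ and let $d=6D$. A triple $(\omega_1,\omega_2,\omega_3)$ of integers is \emph{admissible} if each $\omega_i\ge10$ and their sum is odd and at most $5D$.

\begin{definition}[Block]
The block of an admissible triple consists of three pairwise adjacent \emph{roots} $r_1,r_2,r_3$ and an \emph{interior} $I$ of $d+1$ further vertices. Choose a vertex $o\in I$ and disjoint sets $P_1,P_2,P_3\subseteq I\setminus\{o\}$ with $|P_i|=\omega_i-2$, and let $P=P_1\cup P_2\cup P_3$.
\begin{enumerate}
\item The neighbors of $r_i$ in $I$ are the vertices of $P_i\cup\{o\}$.
\item The graph on $I$ is obtained from a complete graph by deleting the edges from $o$ to three vertices of $P$, and a perfect matching on the other vertices of $P$.
\end{enumerate}
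The vertices of $I\setminus(P\cup\{o\})$ are called \emph{plain}.
\end{definition}

The matching exists because $|P|$ is odd. We attach one of the three non-neighbors of $o$ to each root and choose the matching arbitrarily; these choices play no role. Every interior vertex has degree exactly $d$, the root $r_i$ has $\omega_i-1$ neighbors in $I$, and there are at least $D+6$ plain vertices. The next lemma, proved in Appendix \ref{appendix:block}, says that a block survives in a minor either entirely or not at all.

\begin{lemma}\label{lemma:block}
Let $G$ contain a block, and suppose that every edge of $G$ meeting its interior $I$ belongs to the block. Consider a model in $G$ of a graph $H$ with $\delta(H)\ge d$, in which some branch set is contained in $I$. Then each vertex of $I$ is a branch set by itself, the roots lie in three distinct branch sets, and every edge meeting $I$ gives an edge of $H$.
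\end{lemma}

\begin{definition}[Decorated Triangulation]
Let $T$ be a triangulation, and let $\omega$ assign weights to its corners so that each face receives an admissible triple. A decorated triangulation $G(T,\omega)$ is obtained by attaching to each face a block of its triple, each root being identified with the vertex of the corresponding corner. We call $T$ the \emph{skeleton}. The \emph{surplus} of a face $f$ is
\[
\sigma(f)=\sum_{v\in f}\omega(v,f)-3D.
\]
We call $(T,\omega)$ \emph{tight} if all surpluses are non-negative and their sum is $12D$.
\end{definition}

A vertex $v$ of $T$ has as many corners as neighbors in $T$. Hence
\begin{equation}\label{equation:degree}
\deg_{G(T,\omega)}(v)=\sum_{f\ni v}\omega(v,f).
\end{equation}
Intuitively, weights are angles, measured so that $d$ is a full turn, and surplus is curvature. Tightness says that there is just enough curvature to close up a sphere.

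\begin{theorem}[Rearrangement]\label{theorem:rearrangement}
Let $(T,\omega)$ be tight, and let $H$ be a minor of $G(T,\omega)$ with $\delta(H)\ge d$. Then $H$ is a $d$-regular decorated triangulation $G(T',\omega')$. Moreover, there is an injection $\pi$ from the faces of $T'$ to the faces of $T$, together with a weight-preserving bijection between the corners of $f$ and of $\pi(f)$ for each $f$. The image of $\pi$ contains every face of positive surplus.
\end{theorem}

\begin{proof}
Fix a model of $H$. Call a face of $T$ \emph{live} if the interior of its block contains a branch set, and let $\ell$ be the number of live faces. Let $W$ be the set of branch sets meeting $V(T)$, and let $n=|W|$. By Lemma \ref{lemma:block}, the other vertices of $H$ are exactly the interior vertices of the live blocks, and the roots of each live block lie in three distinct members of $W$.

Obtain $H^+$ from $H[W]$ by adding, for each live face $f$, a vertex $x_f$ adjacent to these three members. We claim that $H^+$ is planar. The roots of a block are pairwise adjacent, so $X\cap V(T)$ is connected in $T$ for each $X\in W$. If $X,Y\in W$ are joined by an edge that meets an interior, then both contain roots of that block, so they are also joined by an edge of $T$. Thus $H^+$ is a minor of the planar graph obtained from $T$ by inserting a vertex of degree three in each live face. This proves the claim.

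Since $\delta(H)\geq 6$, the graph $H$ is not planar. Hence $\ell\ge1$ and $n\ge3$. By Euler's formula, $H[W]$ has at most $3n-6$ edges. The edges at the vertices $x_f$ form a bipartite planar graph, so $3\ell\le2(n+\ell)-4$, that is, $\ell\le2n-4$. Therefore
\begin{align*}
dn\ \le\ \sum_{X\in W}\deg_H(X)&=2|E(H[W])|+\sum_{f\text{ live}}\bigl(3D-3+\sigma(f)\bigr)\\
&\le(6n-12)+(2n-4)(3D-3)+12D\ =\ dn.
\end{align*}
Equality holds throughout. So $H$ is $d$-regular, $H[W]$ has $3n-6$ edges, $\ell=2n-4$, and all faces of positive surplus are live. Each surplus is at most $2D$, so $\ell\ge6$ and $n\ge5$.

In a drawing of $H^+$ on the sphere, $T'=H[W]$ is a triangulation. Each $x_f$ lies in a face of $T'$ and is adjacent to its three vertices. No two of them can lie in the same face, and there are $2n-4$ of them. So each face of $T'$ contains exactly one $x_f$, and we let $\pi$ send it to $f$.
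\end{proof}

\section{A Realization of Computations by Tilings}

It is convenient to describe computations by conditions on pairs of adjacent lattice points.

\begin{definition}[Tile System]\label{definition:tiles}
A tile system $\TS$ consists of a finite set $\Gamma$ of tiles, a tile $\gamma_0$, relations $R_h,R_v\subseteq\Gamma^2$, and sets $\Gamma_{\fleft},\Gamma_{\fright},\Gamma_{\ftop}\subseteq\Gamma$. A \emph{tiling of height $s$} is a map $\tau:Q_s\to\Gamma$ such that
\begin{enumerate}
\item $\tau(0,0)=\gamma_0$;
\item $\tau(0,y)\in\Gamma_{\fleft}$ and $\tau(y,y)\in\Gamma_{\fright}$ for $1\le y\le s$;
\item $\tau(x,s)\in\Gamma_{\ftop}$ for $0\le x\le s$;
\item $(\tau(x,y),\tau(x+1,y))\in R_h$ and $(\tau(x,y),\tau(x,y+1))\in R_v$ whenever the points involved lie in $Q_s$.
\end{enumerate}
\end{definition}

The next lemma is the usual simulation, recalled in Appendix \ref{appendix:tiles}. The two paints are needed only for counting obstructions.

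\begin{lemma}\label{lemma:tiles}
From a machine $M$ one can construct in polynomial time a tile system $\TS_M$ with $O(|M|^4)$ tiles, some of which are painted red or blue, with the following property. The tilings of height $s$ correspond to the halting runs of at most $s$ steps in which each step has been painted red or blue. The number of red (blue) tiles in the tiling is the number of red (blue) steps.
\end{lemma}

\section{Encoding Tilings by Degrees}

In this section, we express the conditions of a tile system by the equations $\deg(v)=d$. Fix a tile system $\TS$ and an integer $t\ge1$.

\subsection{Pieces}

Let $T$ be the triangulation obtained from the octahedron by subdividing each face regularly into $(t+60)^2$ triangles. Six vertices have degree four and all others have degree six. Identify one subdivided face with the part of $\Lambda$ given by
\[
x\ge-20,\qquad y-x\ge-20,\qquad y\le t+20 .
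\]
The \emph{depth} of a vertex of $T$ is its distance from $Q_t$. Vertices of depth less than $20$ lie strictly inside this part. We orient the sphere so that it agrees with the plane there. The \emph{seed} is the face $f_0$ with vertices $(0,0)$, $(0,-1)$ and $(-1,-1)$.

Vertices of depth at least $8$ get the \emph{blank} label. A \emph{label} for any other vertex $p$ consists of the following data.
\begin{enumerate}
\item Its \emph{position}, which is $p$ modulo $10\Z^2$, and its depth.
\item Its \emph{flags}. A point $(x,y)\in Q_t$ has the flag $\fleft$ if $x=0$, $\fright$ if $x=y$, and $\ftop$ if $y=t$. The vertices of $f_0$ have the flag $\fseed$.
\item A tile, if $p\in Q_t$.
\end{enumerate}
Only the tile is a matter of choice. All labels belong to a set of size $O(|\Gamma|)$ that does not depend on $t$.

\begin{definition}[Piece]
A piece is a face of $T$ together with labels for its vertices, whose tiles satisfy all conditions for a tiling of height $t$ that involve only these vertices. A piece is \emph{central} if its vertices have depth at most $2$.
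\end{definition}

The \emph{position} of a piece without blank labels is the set of positions of its vertices. It is a triangle of the torus $\Lambda/10\Z^2$, in which each vertex lies in six triangles and each edge in two. The seed has exactly one piece, because its only vertex in $Q_t$ is the origin.

\subsection{Weights}

Number the unordered pairs of possible non-blank labels $1,\dots,m$, independently of $t$. The \emph{color} of an edge of a piece is the number of the pair of labels at its ends, or $0$ if an end is blank. Let $u,v,w$ be the vertices of a piece in counterclockwise order. For its corner $\kappa$ at $u$, we call $uv$ the \emph{tail edge} and $uw$ the \emph{head edge}, and we write $\tail(\kappa)$ and $\head(\kappa)$ for their colors. Let
\[
\beta=6m^6+1,\qquad z_i=\sum_{j=1}^{6}i^j\beta^{j-1}\quad(0\le i\le m),\qquad D=100\beta^6+1,\qquad d=6D.
\]
Then $0\le z_i<\beta^6$. The number $d$ is polynomial in $|\Gamma|$ and independent of $t$.

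\begin{lemma}\label{lemma:sums}
If $k\le6$ and $z_{i_1}+\dots+z_{i_k}=z_{j_1}+\dots+z_{j_k}$, then $i_1,\dots,i_k$ and $j_1,\dots,j_k$ are equal as multisets.
\end{lemma}
\begin{proof}
There are no carries in base $\beta$. So the two multisets have the same first six power sums, and they are equal by Newton's identities.
\end{proof}

We define two functions on the corners of $T$. At each vertex of degree four choose one corner and give it $\mu=3$. All other corners have $\mu=1$. The six faces containing the chosen corners are the \emph{caps}. Their vertices are blank, so each cap has one piece. Next, choose a path from $f_0$ to a cap in the vertex-face incidence graph of $T$. The edges of this path are corners. Give them alternately $\eta=+1$ and $\eta=-1$, starting with $+1$, and give all other corners $\eta=0$. The weight of a corner $\kappa$ of a piece is
\begin{equation}\label{equation:weight}
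\omega(\kappa)=\mu(\kappa)D+14\,\bigl(z_{\head(\kappa)}-z_{\tail(\kappa)}\bigr)+2\eta(\kappa).
\end{equation}
Note that $|\omega(\kappa)-\mu(\kappa)D|<14\beta^6<D/7$.

Each edge of a piece is once a head edge and once a tail edge, so the middle terms cancel over a piece. Hence the seed has surplus $2$, one cap has surplus $2D-2$, five caps have surplus $2D$, and all other pieces have surplus $0$. In particular, all the triples are admissible. The only purpose of $\eta$ is to give the seed a positive surplus, so that no minor of minimum degree $d$ can discard it.

\subsection{Assemblies}

\begin{definition}[Assembly]
An assembly is a triangulation in which each face is a copy of a piece, and exactly one face is a copy of the seed. The corners of a face are matched bijectively with those of its piece, in either orientation, and inherit their labels, heads, tails and weights. An assembly is \emph{balanced} if the weights at each vertex sum to $d$.
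\end{definition}

We do not require that the corners at a vertex agree on its label. By \eqref{equation:degree}, an assembly is balanced exactly when its decorated triangulation is $d$-regular.

A tiling $\tau$ of height $t$ selects one piece for each face of $T$. This gives a tight assembly $T_\tau$. It is balanced, since around every vertex the values of $\mu$ sum to $6$, the values of $\eta$ sum to $0$, and the middle terms of \eqref{equation:weight} telescope. We denote its decorated triangulation by $G_\tau$.

Our goal is the converse: every balanced assembly contains a tiling. A \emph{circuit} is a cyclic sequence of distinct corners in which the head of each corner equals the tail of the next.

\begin{lemma}\label{lemma:decode}
Each vertex of a balanced assembly has at most six corners, and these can be partitioned into circuits.
\end{lemma}
\begin{proof}
Suppose the vertex has $k$ corners and their values of $\mu$ sum to $a\ge k$. Then $|6D-aD|<aD/7$, which forces $a=6$. So $k\le6$ and
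\[
14\sum_\kappa\bigl(z_{\head(\kappa)}-z_{\tail(\kappa)}\bigr)=-2\sum_\kappa\eta(\kappa).
\]
The right side has absolute value at most $12$, so both sides vanish. By Lemma \ref{lemma:sums}, there is a permutation of the corners that sends each $\kappa$ to a corner whose tail is $\head(\kappa)$. Its cycles are circuits.
\end{proof}

Short circuits are classified by the next lemma, which is proved in Appendix \ref{appendix:circuits}.

\begin{lemma}\label{lemma:circuits}
Suppose a circuit has at most six corners, one of which belongs to a central piece. Then none of its pieces has a blank label, and one of the following holds.
\begin{enumerate}
\item \emph{(Hexagon.)} There are six corners, all with the same label. The positions of their pieces are the six triangles containing the position of this label.
\item \emph{(Runs.)} The circuit consists of one or two runs of three consecutive corners. The three pieces of a run have the same position.
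\end{enumerate}
\end{lemma}

The second case describes the unintended solutions. They are inevitable: the weights of a piece of surplus zero sum to $d/2$.

\subsection{Flat Vertices}

Fix a balanced assembly. Call a vertex \emph{flat} if its corners form a hexagon in the sense of Lemma \ref{lemma:circuits}. A flat vertex has a well-defined label, and hence a position, a depth and flags.

\begin{lemma}\label{lemma:seed}
The three vertices of the copy of the seed are flat.
\end{lemma}
\begin{proof}
Let $\kappa$ be the corner of this face at a vertex $v$, and consider its circuit at $v$. If this is not a hexagon, then $\kappa$ is consecutive with another corner $\kappa'$ in a run. Their pieces have the same position and share a non-zero color. So the piece of $\kappa'$ has a label with the flag $\fseed$, and its face in $T$ shares a vertex with $f_0$. Two faces that share a vertex and have the same position are equal. Thus $\kappa'$ also belongs to the unique copy of the seed. This is impossible, since a face has only one corner at $v$.
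\end{proof}

\begin{lemma}[Propagation]\label{lemma:propagation}
Let $uvw$ be a face. If $u$ and $v$ are flat and have depth at most $1$, then $w$ is flat.
\end{lemma}
\begin{proof}
Let $f=uvw$, and let $f',g,h$ be the other faces at the edges $uv,uw,vw$, respectively. All four are central. The faces $f,f',g$ are distinct faces at the flat vertex $u$, so they have distinct positions. The same holds for $f,f',h$ at $v$.

The two triangles of the torus that contain the positions of both $u$ and $v$ are the positions of $f$ and $f'$. If $g$ and $h$ had the same position, it would be a third such triangle. Hence $f,g,h$ give three central corners at $w$ with distinct positions of their pieces. At most two runs fit into the corners at $w$. By Lemmas \ref{lemma:decode} and \ref{lemma:circuits}, one of these three corners lies on a hexagon, and so $w$ is flat.
\end{proof}

\begin{theorem}\label{theorem:assembly}
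For every balanced assembly there are a tiling $\tau$ of some height $s$ and an embedding of $\Lambda[Q_s]$ as a subgraph of the assembly, which sends each $p\in Q_s$ to a flat vertex with tile $\tau(p)$.
\end{theorem}
\begin{proof}
Call a vertex \emph{good} if it is flat, has depth $0$, and has a flat neighbor. Let $v$ be good. Every flat neighbor of $v$ has depth at most $1$. Applying Lemma \ref{lemma:propagation} repeatedly around $v$, we find that all six neighbors are flat. Therefore, for each direction $e$, exactly one neighbor has the position of $v$ shifted by $e$. Denote it by $v+e$. We have the following facts.
\begin{enumerate}
\item[(a)] If $v+e$ has depth $0$, then it is good and $(v+e)+(-e)=v$.
\item[(b)] The vertex $v+(1,1)$ is adjacent to both $v+(1,0)$ and $v+(0,1)$.
\item[(c)] The labels of $v$ and $v+e$ are the labels of two lattice points $p$ and $p+e$ in one piece.
\end{enumerate}
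Here (a) is immediate, (b) holds because all six triangles occur as positions of faces at $v$, and (c) holds because the two vertices share a face and the directions are distinct modulo $10$.

A \emph{$y$-row} is a sequence $v_0,\dots,v_y$ of good vertices with $v_{x+1}=v_x+(1,0)$, in which exactly the first term has the flag $\fleft$ and exactly the last has the flag $\fright$. The vertex $v_x$ determines both $x$ and $y$. Indeed, by (a), the numbers $x$ and $y-x$ count the steps from $v_x$ in the directions $(-1,0)$ and $(1,0)$ until the respective flag first appears. By Lemma \ref{lemma:seed}, the vertex of the seed that carries the label of the origin is a $0$-row.

By (c), either all or none of the vertices of a $y$-row have the flag $\ftop$. Suppose none does. If $p\in Q_t$ lacks this flag, then $p+(0,1)$ and $p+(1,1)$ lie in $Q_t$. So by (a) and (c), the vertices
\[
v'_x=v_x+(0,1)\quad(0\le x\le y),\qquad v'_{y+1}=v_y+(1,1)
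\]
are good. For $x<y$, the vertex $v_x+(1,1)$ is adjacent to $v_{x+1}$ by (b), and its position shows that it equals $v'_{x+1}$. Using (b) again, we get $v'_{x+1}=v'_x+(1,0)$ for all $x\le y$. The point $p+(0,1)$ never has the flag $\fright$, and has $\fleft$ exactly when $p$ does. The point $p+(1,1)$ never has $\fleft$, and has $\fright$ exactly when $p$ does. Hence $v'_0,\dots,v'_{y+1}$ is a $(y+1)$-row.

Start from the $0$-row and repeat this step. All the vertices obtained are distinct, so the process ends, with an $s$-row that has the flag $\ftop$. Send $(x,y)$ to the $x$-th vertex of the $y$-row. This embeds $\Lambda[Q_s]$. The tiles of these vertices satisfy Conditions 1--3 of Definition \ref{definition:tiles} because of their flags, and Condition 4 because of (c).
\end{proof}

\subsection{The Reduction}

For a machine $M$, let $d(M)$ be the number $d$ defined above for the tile system $\TS_M$.

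\begin{theorem}[Reduction]\label{theorem:reduction}
The number $d(M)$ is computable and at most $|M|^{O(1)}$. Given $M$ and $t\ge1$, one can construct in time polynomial in $|M|+t$ a graph $G_{M,t}$ with the following properties.
\begin{enumerate}
\item If $M$ has a halting run of at most $t$ steps, then some minor of $G_{M,t}$ is a $d(M)$-regular decorated triangulation.
\item If $H$ is a minor of $G_{M,t}$ with $\delta(H)\ge d(M)$, then $H$ is $d(M)$-regular, and $M$ has a halting run of at most $2\,\tw(H)$ steps.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply the construction to $\TS_M$ and $t$. If some face of $T$ has no piece, then there is no tiling of height $t$, and we let $G_{M,t}=K_1$. Otherwise we build an assembly $T^*$ that offers all pieces at once.

A face with one piece is kept. Let $abc$ be a face with $k\ge2$ pieces. It is neither the seed nor a cap, so its pieces have surplus $0$. Put $c_0=c$. For $i=1,\dots,k$, insert a vertex $c_i$ into the face $abc_{i-1}$ and join it to $a$, $b$ and $c_{i-1}$. Make the face $ac_ic_{i-1}$ a copy of the $i$-th piece, with $c_i$ in the role of $b$ and $c_{i-1}$ in the role of $c$. Make the other new faces copies of the first piece. The resulting assembly $T^*$ is tight. Let $G_{M,t}$ be its decorated triangulation, which has polynomial size.

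To select the $i$-th piece of $abc$, contract $c_0,\dots,c_{i-1}$ into $c$, contract $c_i,\dots,c_k$ into $b$, and delete the interiors of the other blocks inside $abc$. This can be done independently in all faces. So $G_\tau$ is a minor of $G_{M,t}$ for every tiling $\tau$ of height $t$, provided we use the same block for all copies of a piece. Together with Lemma \ref{lemma:tiles}, this proves the first property.

Now let $H$ be as in the second property. By Theorem \ref{theorem:rearrangement}, it is a $d$-regular decorated triangulation whose faces are copies of distinct faces of $T^*$, including the seed. Thus its skeleton is a balanced assembly. By Theorem \ref{theorem:assembly}, there is a tiling of some height $s$ such that $H$ contains $\Lambda[Q_s]$. Then $s\le2\,\tw(H)$, and Lemma \ref{lemma:tiles} gives the run.
\end{proof}

\section{Applications of Theorem \ref{theorem:reduction}}

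\noindent{\bf Undecidability.} We treat Problem \ref{problem:main} and three variants together.

\begin{theorem}\label{theorem:undecidable}
Let $\K_d$ be one of the following classes:
\begin{enumerate}
\item the graphs of minimum degree at least $d$;
\item the $d$-regular graphs;
\item the $3$-connected $d$-regular graphs that are not Hamiltonian;
\item the $d$-edge-connected graphs with at least two vertices.
\end{enumerate}
It is undecidable, given $d$ and a finite set $\F$, whether every graph in $\K_d$ has a minor in $\F$. Moreover, no computable function of $d$ and $\F$ bounds the least treewidth of a counterexample whenever one exists.
\end{theorem}
\begin{proof}
Let $G$ be a $d$-regular decorated triangulation with $n$ skeleton vertices. By \eqref{equation:degree}, its surpluses sum to $dn-3D(2n-4)=12D$. So it has at least six faces, and $n\ge5$. Deleting the skeleton leaves $2n-4>n$ components, so $G$ is not Hamiltonian. Deleting any two vertices leaves the skeleton connected, and leaves each interior connected and attached to the skeleton. Thus $G\in\K_d$ in the first three cases.

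Let $G'$ be obtained from $G$ by adding a vertex adjacent to all others. Any $k\geq1$ vertices of $G$ send at least $k\max\{1,d+2-k\}\ge d+1$ edges to the rest of $G'$. Thus $G'\in\K_{d+1}$ in the fourth case.

Suppose the problem is decidable, and let $M$ be a deterministic machine. Put $d=d(M)$. Let $\K=\K_d$ in the first three cases and $\K=\K_{d+1}$ in the fourth. Let $\F_j$ consist of the graphs in $\K$ with at most $j$ vertices. By the graph minor theorem, there is a $j$ such that every graph in $\K$ has a minor in $\F_j$. Our decision procedure finds such a $j$.

If $M$ halts in $t$ steps, then $G_{M,t+1}$ has a minor $G$ as above. In the first three cases, $G$ has a minor $H\in\F_j$. In the fourth, $G'$ has a minor in $\F_j$, and we obtain $H$ by deleting the branch set of the added vertex, if there is one. In all cases $H$ is a minor of $G_{M,t+1}$ with $\delta(H)\ge d$ and at most $j$ vertices. Theorem \ref{theorem:reduction} gives $t\le2j$. So running $M$ for $2j$ steps decides whether it halts, a contradiction.

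Finally, for given $d$ and $\F$, the statement is effectively expressible in MSO$_2$, so it can be tested on all graphs of any given treewidth. A computable bound on the width would therefore make the problem decidable.
\end{proof}

\noindent{\bf Growth of the Obstruction Sets.} A minor can only use pieces that are present in the original graph. Since red and blue steps can be traded against each other, one machine yields many obstructions. The details are in Appendix \ref{appendix:many}.

\begin{proposition}\label{proposition:many}
If a deterministic machine $M$ halts after exactly $t\ge1$ steps, then $\Obs(d(M))$ contains $t+1$ non-isomorphic $d(M)$-regular graphs of treewidth at least $t/2$.
\end{proposition}

To reach all large degrees we use the following result.

\begin{lemma}[Fijav\v{z} and Wood \cite{FW10}]\label{lemma:join}
Let $H\in\Obs(d_0)$ be $d_0$-regular, and let $d_0\le d\le|V(H)|$. Adding $d-d_0$ pairwise non-adjacent vertices, each adjacent to all vertices of $H$, gives a graph in $\Obs(d)$.
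\end{lemma}

\begin{theorem}\label{theorem:growth}
There is an $\varepsilon>0$ such that, for all sufficiently large $d$, the set $\Obs(d)$ contains at least $\BB(\lfloor d^\varepsilon\rfloor)$ graphs of treewidth at least $\BB(\lfloor d^\varepsilon\rfloor)$.
\end{theorem}
\begin{proof}
Take an $n$-state Turing machine that halts after $\BB(n)$ steps. Folding its tape and slowing it down gives a deterministic machine $M_n$ with $|M_n|=O(n)$ that halts after at least $2\,\BB(n)$ steps. There is a constant $c$ with $d(M_n)\le n^c$ for all $n\ge2$.

Let $\varepsilon=1/c$ and $n=\lfloor d^\varepsilon\rfloor$. For large $d$ we have $d(M_n)\le d<(n+1)^c<\BB(n)$. Proposition \ref{proposition:many} gives more than $\BB(n)$ regular graphs in $\Obs(d(M_n))$ of treewidth at least $\BB(n)$. Each has more than $d$ vertices, so Lemma \ref{lemma:join} extends it to a graph in $\Obs(d)$. The extensions are non-isomorphic, because the added vertices are exactly those of degree greater than $d$.
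\end{proof}

\noindent{\bf Unprovability.} For explicitly given $d$ and $\F$, the statement that $\F$ is $d$-unavoidable is a $\Pi_1$ sentence of arithmetic. It is true for $\F=\Obs(d)$.

\begin{theorem}\label{theorem:unprovable}
Let $\mathsf{T}$ be a consistent, computably axiomatized theory that interprets Peano arithmetic. For all sufficiently large $d$, there is no finite set $\F$ of graphs of minimum degree at least $d$ for which $\mathsf{T}$ proves that $\F$ is $d$-unavoidable.
\end{theorem}
\begin{proof}
Consider the program that, on input $d$, searches for such a set and proof, and then runs for more steps than the largest number of vertices of a graph in $\F$. Every $\Pi_1$ sentence provable in $\mathsf{T}$ is true. So if the search succeeds, then $\F$ contains $\Obs(d)$ up to isomorphism. For large $d$, the program then halts after more than $\BB(\lfloor d^\varepsilon\rfloor)$ steps, by Theorem \ref{theorem:growth}. But the program with $d$ built in is a $2$-symbol Turing machine with $O(\log d)$ states. For large $d$ this is a contradiction.
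\end{proof}

\noindent{\bf Algorithms for Contraction Degeneracy.} A \emph{proof system} is a polynomial-time computable function from strings onto the propositional tautologies. A proof system $U$ is \emph{p-optimal} if, for every proof system $P$, there is a polynomial-time computable $g$ with $U(g(x))=P(x)$ for all $x$. Given Theorem \ref{theorem:reduction}, the next proof follows the method of Chen and Flum \cite{CF10,CF12}.

\begin{theorem}\label{theorem:uniform}
The following are equivalent.
\begin{enumerate}
\item There is an algorithm that decides, given $G$ and $d$, whether $G$ has a minor of minimum degree at least $d$, and that runs in polynomial time for every fixed $d$.
\item There is a p-optimal proof system.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mathfrak{A}$ be such an algorithm. Let $P$ be any program that outputs formulas and carries an explicit polynomial clock. From $P$ we can compute a machine $M_P$ that guesses a string $x$ and an assignment, and halts exactly when the assignment falsifies $P(x)$. We can also compute a polynomial $q\geq 1$ such that $M_P$ has a halting run of at most $q(|x|)$ steps whenever $P(x)$ is falsifiable.

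Define $U(P,x,1^k)$ as follows. Spend at most $k$ steps on computing $P(x)$ and running $\mathfrak{A}$ on $(G_{M_P,q(|x|)},d(M_P))$, including the construction of this input. If this ends with the answer no, output $P(x)$. Otherwise, and on malformed inputs, output a fixed tautology. The function $U$ is polynomial-time computable, and it outputs only tautologies by the first part of Theorem \ref{theorem:reduction}. If $P$ is a proof system, then $M_P$ has no halting run, so the answer is always no by the second part. Since $d(M_P)$ does not depend on $x$, the computation takes at most $r(|x|)$ steps for some polynomial $r$. Then $U(P,x,1^{r(|x|)})=P(x)$. Hence $U$ is a p-optimal proof system.

Conversely, let $U$ be p-optimal. Let $\F_{d,j}$ be the set of graphs of minimum degree at least $d$ with at most $j$ vertices. Consider the following assertion: on every graph with at most $n$ vertices and minimum degree at least $d$, the minor test of \cite{RS95} finds a member of $\F_{d,j}$ within $cn^c$ steps. The Cook--Levin construction gives a formula $\varphi_{d,j,c,n}$ that is a tautology exactly when this assertion holds. It is constructed in time polynomial in $n$ for fixed $d,j,c$.

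For each $d$, by the graph minor theorem, there are $j$ and $c$ such that these formulas are tautologies for all $n$. Extending $U$ by a new proof of length $n$ for each of them gives a proof system. By p-optimality, there is then a polynomial-time program $N$ with $U(N(1^n))=\varphi_{d,j,c,n}$ for all $n$.

On input $(G,d)$ with $n=|V(G)|$, run one process for each triple $(j,c,N)$, where $N$ ranges over all programs. As in Levin's universal search, the $i$-th process gets a $2^{-i}$ share of the time. A process answers yes if $G$ has a minor in $\F_{d,j}$. Otherwise it answers no if $U(N(1^n))=\varphi_{d,j,c,n}$, and gives no answer if not. Every answer is correct. For each fixed $d$, the triple found in the previous paragraph answers in polynomial time.
\end{proof}

\section{Conclusion and Future Directions}

We have shown that width-based automated theorem proving cannot be completed by any computable stopping rule, even for conjectures that mention only minimum degree and minors. Reductions to bounded treewidth must therefore use features of the particular conjecture. Our results concern families of statements, and they do not exclude such a reduction for any individual one, such as Tutte's flow conjectures.

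Several questions remain open. First, we do not know whether Problem \ref{problem:main} is decidable when $\F$ consists of a single graph. Our proof queries the sets $\F_j$, and it does not exhibit a small explicit set $\F$ for which the question is independent of ZFC.

Second, Theorem \ref{theorem:undecidable} covers edge-connectivity but not vertex-connectivity. Our blocks are attached along three vertices, and adding apex vertices raises connectivity and degree by the same amount. Is the size of a minor-minimal $k$-connected graph bounded by a computable function of $k$?

Finally, we have made no attempt to optimize $\varepsilon$, and the degrees in our construction are very large. It would be interesting to know how soon after $d=5$ the sets $\Obs(d)$ become impossible to describe.

\appendix

\section{Proof of Lemma \ref{lemma:block}}\label{appendix:block}

Call a branch set \emph{inner} if it is contained in $I$, and \emph{rooted} if it contains a root. A branch set that meets $I$ is inner or rooted, since it is connected. So an inner set is adjacent only to inner sets and to at most three rooted sets. Let $d+1-j$ be the number of inner sets. As there is at least one, $\delta(H)\ge d$ gives $0\le j\le3$.

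Let $A$ be the set of vertices of $I$ that lie in no inner set, and let $b=\sum(|X|-1)$, summed over the inner sets $X$. Then $|A|+b=j$, and at most $|A|+2b\le6$ vertices of $I$ fail to be branch sets by themselves. Hence some plain vertex is a branch set. It has at most $d-j$ inner neighbors, and each of its rooted neighbors contains a vertex of $A$. It follows that $|A|=j$, that $b=0$, and that the vertices of $A$ lie in $j$ distinct rooted sets.

Suppose $j\ge1$, and let $r_i$ be a root in one of these $j$ sets. Each vertex of $P$ has exactly one non-neighbor in $I$, which we call its mate. Discard the vertices of $P_i$ that lie in $A$ or whose mate lies in $A$. The vertex $o$ accounts for at most three of them, and every other vertex of $A$ for at most two. So at most seven are discarded. As $|P_i|\ge8$, some $x\in P_i$ remains. The branch set $\{x\}$ has at most $d-j-1$ inner neighbors. Its only neighbor outside $I$ is $r_i$, so its rooted neighbors are among the $j$ sets above. Its degree is at most $d-1$, a contradiction.

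Thus $j=0$, and every vertex of $I$ is a branch set. Such a vertex has exactly $d$ neighbors in $G$. They must lie in $d$ distinct branch sets, all adjacent to it in $H$. Applied to $o$, this shows that the roots lie in three distinct branch sets. \qed

\section{Proof of Lemma \ref{lemma:tiles}}\label{appendix:tiles}

Let $q_0$ be the initial state, $q_h$ the halting state, and $\sqcup$ the blank symbol. No transition leaves $q_h$. A tile has four entries (south, north, west, east). We take the following unpainted tiles, for all symbols $a$ and states $q$:
\begin{gather*}
\gamma_0=(\#,(q_0,\sqcup),\cdot,\cdot),\qquad (a,a,\cdot,\cdot),\qquad ((q_h,a),(q_h,a),\cdot,\cdot),\\
(a,(q,a),\overrightarrow{q},\cdot),\qquad (a,(q,a),\cdot,\overleftarrow{q}).
\end{gather*}
For each transition that reads $a$ in state $q$, writes $b$ and enters $p$, we take a red and a blue copy of
\[
((q,a),b,\cdot,\overrightarrow{p})\qquad\text{or}\qquad((q,a),b,\overleftarrow{p},\cdot),
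\]
according as the head moves right or left. The relation $R_h$ requires the east entry of the first tile to equal the west entry of the second, and $R_v$ does the same for north and south. The set $\Gamma_{\fleft}$ consists of the tiles with west entry $\cdot$. The set $\Gamma_{\fright}$ consists of those with east entry $\cdot$ and south entry $\sqcup$. The set $\Gamma_{\ftop}$ consists of those whose north entry mentions no state other than $q_h$.

We claim that the north entries of row $y$ describe cells $0,\dots,y$ of a configuration reached after $y$ steps, where a halted configuration is repeated. This holds for $y=0$. The south entries of row $y+1$ are the north entries of row $y$ followed by $\sqcup$, so exactly one of them contains a state. An arrow between two tiles is emitted by a transition tile and received by its neighbor, and no arrow leaves the row. If the state is $q_h$, the row therefore copies the configuration. Otherwise it applies one transition, using exactly one painted tile, and every legal transition can be applied with either paint. Finally, the condition on the top row says that the run has halted. \qed

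\section{Proof of Lemma \ref{lemma:circuits}}\label{appendix:circuits}

Let $\kappa_1,\dots,\kappa_k$ be the circuit, where $\kappa_1$ belongs to a central piece. Pieces that share a non-zero color share two labels, and depths within a piece differ by at most one. By induction, the vertices of the piece of $\kappa_i$ have depth at most $i+1\le7$. So no label is blank.

Draw $\Lambda$ in the complex plane with equilateral faces. Edges with the same non-zero color differ by a translation in $10\Z^2$. Translate the faces of the pieces successively by such vectors, so that the head edge $e_i$ of $\kappa_i$ is the tail edge of $\kappa_{i+1}$ for $i<k$. Let $e_0$ be the tail edge of $\kappa_1$. Then $e_i$ arises by rotating $e_{i-1}$ counterclockwise through $\pi/3$ about the vertex of $\kappa_i$, which we call the \emph{pivot} of step $i$. The edge $e_k$ is a translate of $e_0$ by a vector in $10\Z^2$. Since consecutive edges share an end and $k\le6$, this vector is zero. So $e_k=e_0$, and comparing directions gives $k\in\{3,6\}$. Observe that two consecutive steps with different pivots sweep through the same triangle.

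View the edge as a moving segment with ends $A$ and $B$, located at $A_i$ and $B_i$ after step $i$. Let $\zeta=\exp(\pi\sqrt{-1}/3)$, and normalize so that $B_i-A_i=\zeta^i$. Put $\chi_i=1$ if step $i$ has pivot $B$, and $\chi_i=0$ otherwise. Then
\[
A_i-A_{i-1}=\chi_i(\zeta^{i-1}-\zeta^i)=\chi_i\zeta^{i-2}.
\]

If $k=3$, then $A_3=B_0$, so $\chi_1\zeta^{-1}+\chi_2+\chi_3\zeta=1$. Hence $(\chi_1,\chi_2,\chi_3)$ is $(0,1,0)$ or $(1,0,1)$. The pivots alternate, and the circuit is one run.

If $k=6$, then $A_6=A_0$, so $\sum_i\chi_i\zeta^i=0$. As $\zeta^3=-1$, this is equivalent to
\[
\chi_1-\chi_4=\chi_3-\chi_6=\chi_5-\chi_2.
\]
If the common value is $\pm1$, the pivots alternate and all six triangles coincide. If it is $0$, the sequence $(\chi_i)$ has period three. When it is not constant, it is a cyclic shift of $010\,010$ or $101\,101$, and the circuit consists of two runs. When it is constant, all steps have the same pivot and sweep through the six triangles around it. Consecutive corners share a color, and exactly one label of this color has the position of the pivot. So all six corners have the same label. \qed

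\section{Proof of Proposition \ref{proposition:many}}\label{appendix:many}

Let $d=d(M)$. By Lemma \ref{lemma:tiles}, every tiling of $\TS_M$ has height at least $t$ and exactly $t$ painted tiles. For each $i\in\{0,\dots,t\}$, there is a tiling $\tau_i$ of height $t$ with exactly $i$ red tiles. The $d$-regular graph $G_{\tau_i}$ has a minor $H_i\in\Obs(d)$. By Theorem \ref{theorem:rearrangement}, $H_i$ is $d$-regular, and its skeleton is a balanced assembly made of distinct faces of $T_{\tau_i}$. By Theorem \ref{theorem:assembly}, this assembly contains a tiling, so $\tw(H_i)\ge t/2$.

Call a corner red or blue if its label has a tile with that paint. The assembly $T_{\tau_i}$ has $6i$ red and $6(t-i)$ blue corners. The skeleton of $H_i$ has at most that many of each kind. It has at least $6t$ in total, since the $t$ painted tiles of its tiling sit on distinct flat vertices. So it has exactly $6i$ red corners. It remains to see that this number depends only on the isomorphism type of $H_i$.

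First, the graph determines its skeleton. Each interior vertex has a plain neighbor with which it has at least $d-4$ common neighbors. A skeleton vertex has fewer than $4D$ common neighbors with any of its neighbors, because all weights are less than $3D+D/7$ and degrees in the skeleton are at most six. The interiors are the components left after deleting the skeleton. Hence the graph determines the multiset of corner weights.

Second, a corner $\kappa'$ with the same weight as a red corner $\kappa$ is red. Indeed, \eqref{equation:weight} shows that the weight determines $\mu$, and then $z_{\head}-z_{\tail}$. So
\[
z_{\head(\kappa)}+z_{\tail(\kappa')}=z_{\head(\kappa')}+z_{\tail(\kappa)}.
\]
The head and tail of $\kappa$ are distinct non-zero colors. By Lemma \ref{lemma:sums}, $\kappa'$ has the same head and tail. The label of either corner is the unique label common to these two colors. Thus the weights determine the number of red corners, and $H_0,\dots,H_t$ are pairwise non-isomorphic. \qed

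\end{document}
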